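\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Stable uniqueness of symplectic embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that any two symplectic balls of equal capacity in a convex domain $K$, of any dimension, become isotopic when extended to balls of that same capacity in $K\times\CC^N$. More generally, below the least period of a closed characteristic, we determine the stable homotopy type of the space of ellipsoids in any Liouville domain. We also bound the enlargement of a toric target needed to make two embeddings of a star-shaped domain isotopic after multiplying by large disks. This bound cannot be improved in general.
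\end{abstract}

\section{Introduction}

This paper concerns the uniqueness of symplectic embeddings up to isotopy. Let $\omega_0=d\lambda_0$ be the standard form on $\CC^n$, where $\lambda_0=\frac12\sum(x_jdy_j-y_jdx_j)$. Ellipsoids and polydisks are written
$$E(a_1,\dots,a_n)=\Big\{\sum_j\frac{\pi|z_j|^2}{a_j}\le1\Big\},\qquad P(a_1,\dots,a_n)=\prod_jB^2(a_j),$$
where $B^{2n}(c)=E(c,\dots,c)$ is the ball of capacity $c$. We call the $a_j$ axes, write $\mathring X$ for the interior of $X$, and put $s\cdot X=\{\sqrt s\,z\mid z\in X\}$. The space of symplectic embeddings $X\to M$, with the $C^\infty$ topology, is $\Emb(X,M)$. Two embeddings are isotopic if they lie in the same path component.

The basic uniqueness theorem is four dimensional.

\begin{theorem}\label{mcduff} (McDuff \cite{M1} Corollary 1.6)
Any two symplectic embeddings $E(a,b)\to\mathring E(a',b')$ are isotopic.
\end{theorem}

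Cristofaro-Gardiner \cite{CG} extended this to embeddings of concave into convex toric domains. For other domains uniqueness can fail, as was first shown for polydisks by Floer, Hofer and Wysocki \cite{FHW}; see also \cite{GU}, \cite{Co}. Hind found such examples in all higher dimensions.

\begin{theorem}\label{hind} (Hind \cite{H} Theorem 1.5)
Suppose $a_1\le\dots\le a_n$, $a_3>\max(2a_1,a_2)$ and $a_1+a_3<R<2a_1+a_3$. The inclusion of $P(a_1,\dots,a_n)$ in $B^4(R)\times\CC^{n-2}$ is not isotopic to the embedding which exchanges $z_2$ and $z_3$.
\end{theorem}

Hind also proved that his examples do not extend to a common ellipsoid, and raised the question of whether Theorem \ref{mcduff} survives above dimension four. Much has been learned about the existence of embeddings in these dimensions, see \cite{G}, \cite{HK}, \cite{BH}, \cite{O}, and spaces of ellipsoid embeddings are known to carry homology \cite{CM}. Constructing isotopies is another matter, since the proof of Theorem \ref{mcduff} needs holomorphic curves to have codimension two. We know of no bounded domain of dimension greater than four in which the balls of some fixed capacity, however small, have been shown to be isotopic. The trouble is that a small ball may be scattered all over the target, see the discussion in \cite{AKP}.

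We prove that uniqueness holds stably. Given an ellipsoid $E=E(a_1,\dots,a_n)$ and a number $c>0$, let
$$E_N=E(a_1,\dots,a_n,c,\dots,c)\subset\CC^{n+N}.$$
The $N$-fold {\it stabilization} of $f:E\to M$ is the embedding $f\times\id:E_N\to M\times\CC^N$. The main case is $E=B^{2n}(c)$, when $E_N$ is again a ball of capacity $c$.

\begin{theorem}\label{convex}
Let $K\subset\CC^m$ be a compact convex domain with smooth boundary, and let $c>0$. There is an integer $N=N(K,c)$ with the following property. If $E\subset\CC^n$, $n\ge m$, is an ellipsoid with shortest axis $c$, then any two symplectic embeddings $E\to\mathring K\times\CC^{n-m}$ have isotopic $N$-fold stabilizations. If $K$ is a ball, we may take $N=m$.
\end{theorem}

Note that the domain is not shrunk and $K$ is not enlarged. For Hind's target $\mathring B^4(R)\times\CC^{n-2}$, two extra axes suffice. Stable uniqueness also follows for arbitrary convex open sets, since these are exhausted by smooth convex domains.

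Theorem \ref{convex} comes from a result about all homotopy groups, in which convexity plays no role. Let $(W,\lambda)$ be a Liouville domain, that is, a compact manifold with a symplectic form $d\lambda$ whose Liouville vector field points out along the boundary. Let $T(W)\in(0,\infty]$ be the least period of a closed Reeb orbit of $\lambda|_{\partial W}$. We write $\Fr(M)$ for the bundle of symplectic frames of $M$.

\begin{theorem}\label{liouville}
Let $W$ be a Liouville domain of dimension $2n$, let $E\subset\CC^n$ be any ellipsoid, and suppose $c<T(W)$. Then taking the derivative at the origin induces bijections
$$\varinjlim_N\pi_j\,\Emb(E_N,\mathring W\times\CC^N)\longrightarrow\varinjlim_N\pi_j\,\Fr(W\times\CC^N)$$
for all $j\ge0$ and all base points.
\end{theorem}

Thus, stably, a ball behaves like a framed point as long as its capacity is less than the period of every closed characteristic. For convex domains this threshold is exact, and we get the stable homotopy groups for every capacity.

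\begin{corollary}\label{bott}
Let $K\subset\CC^n$ be a compact convex domain with smooth boundary. If $c\ge T(K)$ then the spaces $\Emb(B^{2n+2N}(c),\mathring K\times\CC^N)$ are all empty. If $c<T(K)$ then the direct limits of their homotopy groups are the $\pi_j(U)$, where $U$ is the infinite unitary group. That is, they are $\ZZ$ for $j$ odd and trivial for $j$ even.
\end{corollary}

\begin{proof}
Take the origin in $\mathring K$. The Hofer--Zehnder capacity of $K$ is $T(K)$, see \cite{HZ}, and the capacity of a product of convex domains is the minimum of their capacities, see \cite{HKO}. A compact subset of $\mathring K\times\CC^N$ lies in $(s\cdot K)\times B^{2N}(S)$ for some $s<1$ and some $S$. Hence an embedded ball has $c<T(K)$. The rest is Theorem \ref{liouville}, as $\Fr(K\times\CC^N)\simeq U(n+N)$.
\end{proof}

If the target is an ellipsoid we can also stabilize without leaving the class of ellipsoids. For $R>c$, the construction of Buse and Hind \cite{BH}, recalled in section \ref{susp}, suspends an embedding $E\to\mathring E(b_1,\dots,b_n)$ to an embedding $E_N\to\mathring E(b_1,\dots,b_n,R,\dots,R)$.

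\begin{theorem}\label{ellipsoid}
Suppose that $b_1,\dots,b_n,R>2c$. Then for all $j\ge0$ the direct limit under suspension satisfies
$$\varinjlim_N\pi_j\,\Emb\big(E_N,\mathring E(b_1,\dots,b_n,R,\dots,R)\big)\cong\pi_j(U).$$
In particular, if $R>2c$ then any two embeddings $B^{2n}(c)\to\mathring B^{2n}(R)$ suspend to isotopic embeddings $B^{2n+2N}(c)\to\mathring B^{2n+2N}(R)$ for some $N$.
\end{theorem}

So far the new axes have been shorter than the closed characteristics of the target. Theorem \ref{hind} allows $a_4,\dots,a_n$ to be arbitrarily large, so for general domains multiplying by large disks does not remove all obstructions. Our last theorem says that it does so once the target is enlarged by a definite margin.

Let $\Omega\subset[0,\infty)^m$ be nonempty, relatively open, and closed under decreasing any coordinate. Put
$$Y_\Omega=\{z\in\CC^m\mid(\pi|z_1|^2,\dots,\pi|z_m|^2)\in\Omega\}.$$
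Open balls, ellipsoids and polydisks have this form. An embedding of a compact set is understood to be defined on a neighborhood.

\begin{theorem}\label{toric}
Let $X\subset\CC^n$ be compact and star-shaped, and let
$$f_0:X\to Y_\Omega\times\CC^{n-m},\qquad f_1:X\to\mathring P(a_1,\dots,a_m)\times\CC^{n-m}$$
be symplectic embeddings. Set $\Omega'=\Omega+\prod_j[0,a_j]$. Then for every $S>0$ the embeddings $f_0\times\id$ and $f_1\times\id$ of $X\times B^2(S)^m$ are isotopic in $Y_{\Omega'}\times\CC^n$.
\end{theorem}

When $m=1$, this says that embeddings into open cylinders of capacities $a$ and $b$ become isotopic in the cylinder of capacity $a+b$ after multiplying by one disk. For $b>2a$ no smaller capacity will do. Indeed, consider the inclusion of $P(a,b)$ and the exchange of its coordinates. Suppose their products with $B^2(S)$, $S\ge b$, were isotopic in $B^2(R)\times\CC^2$ with $b<R<a+b$. Multiplying by $B^2(a)$ would give an isotopy of $P(a,a,b,S)$ in $B^4(R+a)\times\CC^2$ forbidden by Theorem \ref{hind}.

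\begin{corollary}\label{margin}
Let $X\subset\CC^n$ be compact and star-shaped, and let $S>0$.
\begin{enumerate}[i.]
\item Any two embeddings $X\to\mathring P(b_1,\dots,b_n)$ become isotopic in $\mathring P(2b_1,\dots,2b_n)\times\CC^n$ after multiplying by $B^2(S)^n$.
\item Suppose $n\ge3$ and $X$ embeds in $\mathring B^2(a)\times\CC^{n-1}$. Then any two embeddings $X\to\mathring B^4(R)\times\CC^{n-2}$ become isotopic in $\mathring B^4(R+4a)\times\CC^n$ after multiplying by $B^2(S)^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement is immediate. For the second, Hind and Kerman's refinement \cite{HK} of Guth's construction \cite{G} embeds any compact subset of $\mathring B^2(a)\times\CC^{n-1}$ in $\mathring P(2a,2a)\times\CC^{n-2}$. Use Theorem \ref{toric} to compare both given embeddings with this one.
\end{proof}

Theorem \ref{hind} shows that the margin $4a$ in part $(ii)$ cannot be replaced by anything less than $a$. So, up to a factor of $4$, Hind's examples are the most persistent that exist in his setting after multiplying by large disks.

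All of our isotopies use extra dimensions. The unstabilized form of Hind's question is not decided here.

\vspace{0.2in}

{\bf Outline of the paper.}

Theorems \ref{convex} and \ref{liouville} are proved in section \ref{main}. Any two embeddings are isotopic in the completion of a connected $W$, and the problem is to push the isotopy back into $W$ without letting its endpoints escape. Section \ref{susp} recalls the suspension of embeddings. In section \ref{reeb} the absence of short Reeb orbits is used to find a map $\partial W\to\CC^l$ which turns slowly and positively along the Reeb flow. Band-limited functions enter here, as they do in the embedding theory of dynamical systems \cite{GT}, \cite{GJ}. In section \ref{compress} this map couples $W$ weakly to a long sequence of new coordinates, each coupling pushing $W$ slightly inwards. The idea is borrowed from repeated interaction models of dissipation in quantum mechanics, see \cite{AP}. The proofs are completed in section \ref{finish}.

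Section \ref{ell} proves Theorem \ref{ellipsoid}, by suspending McDuff's four dimensional results.

Section \ref{disks}, which is independent of the others, proves Theorem \ref{toric}. The large disk is stretched into a strip and wrapped around an annulus, in the manner of Lalonde and McDuff \cite{LM}. The new point is that one strip can carry $f_0$ at one end and $f_1$ at the other.

\section{Closed characteristics and compression.}\label{main}

Here we prove Theorems \ref{convex} and \ref{liouville}. Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=-dH$.

\subsection{Suspension.}\label{susp}

Let $(M,d\lambda)$ be an exact symplectic manifold of dimension $2n$ with complete Liouville flow. Write $x\mapsto s\cdot x$ for the flow at time $\log s$, so that $s\cdot z=\sqrt s\,z$ in $\CC^n$. Let $E\subset\CC^n$ be an ellipsoid. The following is well known.

\begin{lemma}\label{alex}
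The derivative at the origin $\Emb(E,M)\to\Fr(M)$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
Conjugation by the Liouville flows identifies $\Emb(s\cdot E,M)$ with $\Emb(E,M)$. Under this identification, restriction to $s\cdot E$ is homotopic to the identity as $s$ increases to $1$. So we may pass to germs at the origin. By Darboux's theorem with parameters, a compact family of frames extends to a family of charts. Rescaling in these charts deforms any other family of germs with the same derivatives to the charts themselves.
\end{proof}

Given $f\in\Emb(E,M)$, define $A:E\to\RR$ by $f^*\lambda-\lambda_0=dA$ and $A(0)=0$. Fix $\kappa_1,\dots,\kappa_N\ge0$. For $(u,y)\in\CC^n\times\CC^N$ put
$$h=1-\sum_j\kappa_j\pi|y_j|^2,\qquad v=u/\sqrt h.$$
On the set where $h>0$ and $v\in E$, define the {\it suspension}
$$\Sigma_\kappa f(u,y)=\big(h\cdot f(v),\ e^{2\pi i\kappa_1A(v)}y_1,\dots,e^{2\pi i\kappa_NA(v)}y_N\big).$$
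This is a version of the construction in \cite{BH}, Proposition 2.1.

\begin{lemma}
The map $\Sigma_\kappa f$ is a symplectic embedding.
\end{lemma}

\begin{proof}
The image point determines $h$, then $v$, and then $u$ and $y$. Since $\lambda$ and $\lambda_0$ vanish on their Liouville fields, the first component pulls $\lambda$ back to $\lambda_0(u)+h\,d(A(v))$. The others pull $\lambda_0$ back to $\lambda_0(y)+(1-h)\,d(A(v))$. The sum is $\lambda_0+d(A(v))$.
\end{proof}

The formulas show that suspending in several stages is the same as suspending all at once. When all the $\kappa_j$ are equal we treat $\kappa$ as a number. For $0\le\kappa<1/c$ the map $\Sigma_\kappa f$ is defined on $E_N$ and depends continuously on $\kappa$ and $f$. Its derivative at the origin is $df(0)\oplus\id$, and $\Sigma_0f$ is the stabilization of $f$.

\subsection{Functions along the Reeb flow.}\label{reeb}

Let $\varphi^t$ be a smooth flow on a closed manifold $Z$. A prime denotes differentiation along the flow.

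\begin{lemma}\label{band}
Suppose $\varphi^t(x)\ne x$ for all $x\in Z$ and $0<t\le c$. Then for some $l$ there is a smooth map $F:Z\to\CC^l$ such that at every point
$$\omega_0(F,F')>\frac c{2\pi}|F'|^2.$$
\end{lemma}

\begin{proof}
For a complex function $g$ put $D(g)=\mathrm{Im}(\bar gg')-\frac c{2\pi}|g'|^2$. Finite sums of the $D(g)$, with $g$ smooth, form a convex cone in $C^0(Z,\RR)$. We must show that it contains a strictly positive function. If not, the Hahn--Banach theorem gives a probability measure $\mu$ with
\begin{equation}\label{dual}
\int D(g)\,d\mu\le0\quad\text{for all smooth }g.
\end{equation}
As $D(g\circ\varphi^t)=D(g)\circ\varphi^t$, we can replace $\mu$ by a weak limit of its time averages and assume that it is invariant.

Fix $x$ in the support of $\mu$. Choose a nonzero Schwartz function $\psi$ whose transform $\hat\psi(\nu)=\int\psi(t)e^{2\pi i\nu t}dt$ is supported in $(0,1/c)$. If $x$ is periodic, its minimal period $T$ exceeds $c$, and we also require $\hat\psi(1/T)\ne0$.

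For smooth $g$, let $g_\psi=\int\psi(t)\,g\circ\varphi^t\,dt$. This is continuous, and $(g_\psi)'=g_{-\psi'}$. Approximate $\psi$ by smooth compactly supported $\psi_k$, with $\psi_k\to\psi$ and $\psi_k'\to\psi'$ in $L^1$. The $g_{\psi_k}$ are smooth and $D(g_{\psi_k})\to D(g_\psi)$ uniformly, so (\ref{dual}) holds for $g_\psi$.

By Bochner's theorem there is a finite positive measure $\sigma$ on $\RR$ with $\int(g\circ\varphi^t)\,\bar g\,d\mu=\int e^{2\pi i\nu t}d\sigma(\nu)$. It follows that
$$\int|g_\psi|^2d\mu=\int|\hat\psi|^2d\sigma,\qquad\int D(g_\psi)\,d\mu=\int2\pi\nu(1-c\nu)|\hat\psi|^2d\sigma.$$
The factor $\nu(1-c\nu)$ is positive on the support of $\hat\psi$. So (\ref{dual}) forces both integrals to vanish, and $g_\psi(x)=0$.

This holds for every smooth $g$. Hence the push forward of the measure $\psi(t)dt$ by $t\mapsto\varphi^t(x)$ is zero. If this map is injective, then evaluating on the images of compact intervals gives $\psi=0$. Otherwise $x$ is periodic, and integrating the function $e^{2\pi it/T}$ on its orbit gives $\hat\psi(1/T)=0$. Both conclusions contradict the choice of $\psi$.
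\end{proof}

\subsection{Compression.}\label{compress}

Let $\widehat W$ be the completion of the Liouville domain $W$. Define $\rho:\widehat W\to[0,\infty)$ by $\rho(s\cdot x)=s$ for $x\in\partial W$, $s>0$, and $\rho=0$ elsewhere. Then $\mathring W=\{\rho<1\}$. The function $\rho$ is continuous. On $\{\rho>0\}=(0,\infty)\times\partial W$ it is smooth and generates the Reeb flow. We also write $\rho$ for its pullback to $\widehat W\times\CC^N$.

Fix $c<T(W)$ and $0<\epsilon<\Lambda$.

\begin{lemma}\label{step}
There are $\delta,t_0>0$ and a Hamiltonian flow $\phi^t$ on some $\widehat W\times\CC^l$ such that
$$\rho(\phi^t(x,y))\le\max\big(\rho(x)-\delta t^2,\epsilon\big)+\frac{\pi|y|^2}c$$
whenever $0\le t\le t_0$, $\rho(x)\le\Lambda+1$ and $\pi|y|^2\le c$.
\end{lemma}

\begin{proof}
Choose $c<c_1<T(W)$, and apply Lemma \ref{band} to the Reeb flow with the constant $c_1$. Extend $F$ to $\widehat W$ by $F(s\cdot x)=\chi(s)F(x)$ for $x\in\partial W$, and by zero elsewhere. Here $\chi$ is smooth with compact support in $(0,\infty)$, and equals $1$ on $[\epsilon/2,\Lambda+1]$. With $F'=dF(X_\rho)$, there is a $\delta>0$ such that
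\begin{equation}\label{gain}
\omega_0(F,F')-\frac{c_1}{2\pi}|F'|^2\ge4\delta\,\chi(\rho)^2.
\end{equation}

Let $\phi^t$ be the flow of $G(x,y)=\omega_0(y,F(x))$. Hamilton's equations are $\dot y=F(x)$ and $\dot x=V(x,y)$, where $V$ is linear in $y$ and vanishes when $x$ is outside the support of $F$. So the flow is complete. Along it,
$$\dot\rho=-dG(X_\rho)=-\omega_0(y,F'),\qquad\ddot\rho=-\omega_0(F,F')-\omega_0\big(y,dF'(V)\big).$$
The last term is $O(|y|^2)$, and the third derivative of $\rho$ is bounded when $y$ is bounded. By Taylor's theorem, for $0\le t\le1$ and $\pi|y|^2\le c$ we have
$$\rho(\phi^t(x,y))\le\rho(x)+t|y||F'|-\frac{t^2}2\omega_0(F,F')+Ct^2|y|^2+Ct^3,$$
with $F,F'$ evaluated at $x$ and $C$ a constant. Now
$$t|y||F'|\le\frac{\pi|y|^2}{c_1}+\frac{c_1t^2}{4\pi}|F'|^2.$$
Once $Ct^2\le\pi/c-\pi/c_1$, inequality (\ref{gain}) therefore gives
$$\rho(\phi^t(x,y))\le\rho(x)-2\delta\,\chi(\rho(x))^2t^2+Ct^3+\frac{\pi|y|^2}c.$$
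Take $t_0$ so small that also $Ct_0\le\delta$ and $Ct_0^3\le\epsilon/2$. The first three terms then total at most $\rho(x)-\delta t^2$ if $\rho(x)\ge\epsilon/2$, and at most $\epsilon$ otherwise.
\end{proof}

The error $\pi|y|^2/c$ is additive in the new coordinates. On a ball of capacity $c$ its total is at most $1$, however often we repeat this step.

\begin{proposition}\label{cool}
There are an integer $N$ and a Hamiltonian isotopy $\Psi_t$ of $\widehat W\times\CC^N$, $0\le t\le1$, with $\Psi_0=\id$, such that whenever $\rho(x)\le\Lambda$ and $\pi|y|^2\le c$ we have
$$\rho(\Psi_t(x,y))\le\max(\rho(x),\epsilon)+\frac{\pi|y|^2}c,\qquad\rho(\Psi_1(x,y))\le\epsilon+\frac{\pi|y|^2}c.$$
\end{proposition}

\begin{proof}
Choose $k$ with $k\delta t_0^2\ge\Lambda$. Let $N=kl$ and write $y=(y_1,\dots,y_k)$ with $y_j\in\CC^l$. For $j=1,\dots,k$ in turn, run the flow of Lemma \ref{step} for time $t_0$ in the variables $(x,y_j)$. Note that $y_j$ has not moved before the $j$th step. If $x_j$ is the position in $\widehat W$ after $j$ steps, then by induction
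$$\rho(x_j)\le\max\big(\rho(x)-j\delta t_0^2,\epsilon\big)+\sum_{i\le j}\frac{\pi|y_i|^2}c.$$
The right side is at most $\Lambda+1$, so the lemma continues to apply. It gives the first inequality during each step, and the case $j=k$ gives the second.
\end{proof}

\subsection{The proofs of Theorems \ref{convex} and \ref{liouville}.}\label{finish}

The shrinking produced by suspension compensates exactly for the error in Proposition \ref{cool}.

\begin{lemma}\label{retract}
Let $c<T(W)$ and $\Lambda>1$. There is an $N=N(W,c,\Lambda)$ with the following property. Take any continuous family of symplectic embeddings $f$ of an ellipsoid $E$ into $\widehat W\times\CC^k$, of codimension zero, with $\rho\circ f\le\Lambda$. Then the family of $N$-fold stabilizations can be deformed to a family of embeddings into $\mathring W\times\CC^{k+N}$. Every member which starts in $\mathring W\times\CC^{k+N}$ stays there throughout.
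\end{lemma}

\begin{proof}
Choose $c<c'<T(W)$ and $0<\epsilon<1-c/c'$. Apply Proposition \ref{cool} with $c'$ in place of $c$, and let $\Psi_t$ act trivially on $\CC^k$.

First deform through the $\Sigma_\kappa f$, as $\kappa$ increases from $0$ to $1/c'$. We have $\rho(\Sigma_\kappa f(u,y))=h\,\rho(f(v))$ with $0<h\le1$. So the bound $\rho\le\Lambda$ is preserved, and members which start in $\{\rho<1\}$ satisfy $\rho<h$. Also $|y|$ is unchanged. At the end, $h=1-\pi|y|^2/c'>\epsilon$ on $E_N$.

Next compose with $\Psi_t$. Members which started in $\{\rho<1\}$ satisfy
$$\rho\circ\Psi_t\le\max(\rho,\epsilon)+1-h<1.$$
At $t=1$ all members satisfy $\rho\circ\Psi_1\le\epsilon+1-h<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Let
$$\mathcal E_k=\Emb(E_k,\mathring W\times\CC^k)\subset\widehat{\mathcal E}_k=\Emb(E_k,\widehat W\times\CC^k).$$
On the images of any family $(D^j,\partial D^j)\to(\widehat{\mathcal E}_k,\mathcal E_k)$, $j\ge0$, the function $\rho$ is bounded. By Lemma \ref{retract}, after stabilizing the family is homotopic, as a map of pairs, to one with values in $\mathcal E_{k+N}$. Hence the inclusions induce bijections on the direct limits of all homotopy groups. Lemma \ref{alex} identifies those of $\widehat{\mathcal E}_k$, and $\widehat W$ retracts onto $W$.
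\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
Take the origin in $\mathring K$, and let $f_0,f_1$ be two embeddings. The capacity argument in the proof of Corollary \ref{bott} shows that $c<T(K)$. By Lemma \ref{alex}, they are joined by a path $f_s$ in $\Emb(E,\CC^n)$.

Suppose first that $K=B^{2m}(R)$, so that $c<R$. Take $N=m$, and increase $\kappa$ from $0$ to $1/R$ in $\Sigma_\kappa f_s$. The endpoints of the path remain in the target. If $z$ denotes the first $m$ coordinates and $y$ the new ones, the endpoints now lie in $\{\pi|z|^2+\pi|y|^2<R\}$. So they also remain in the target during a unitary isotopy of the $(z,y)$-space ending with the exchange of $z$ and $y$. After this exchange the whole path lies in $\{\pi|z|^2\le c\}$, as required.

In general choose $R$ with $K\subset\mathring B^{2m}(R)$. By the first case, the $m$-fold stabilizations are isotopic in $B^{2m}(R)\times\CC^n$. Apply Lemma \ref{retract} to this isotopy, with $W=K$, $\widehat W=\CC^m$ and $\Lambda$ the maximum of $\rho$ on $B^{2m}(R)$. The number of stabilizations depends only on $K$ and $c$.
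\end{proof}

\section{Embeddings into ellipsoids.}\label{ell}

In this section we prove Theorem \ref{ellipsoid}. Besides Theorem \ref{mcduff}, we use McDuff's existence criterion \cite{M2}. Let $\mathcal N(a,b)$ be the sequence of numbers $ia+jb$, for integers $i,j\ge0$, listed in nondecreasing order with repetitions. Then $\mathring E(a,b)$ embeds symplectically in $E(a',b')$ if and only if $\mathcal N(a,b)\le\mathcal N(a',b')$ term by term.

\begin{lemma}\label{four}
Suppose $2c'<R$ and $2c'<b<L'\le L<2L'$. Then for any $d=(d_1,\dots,d_k)$ there is a symplectic embedding $\mathring E(L,c',d)\to\mathring E(L',R,d)$ which is the identity on $\mathring E(b,c',d)$.
\end{lemma}

\begin{proof}
Choose $\alpha\ge\beta$ with $L/2<\alpha<L'$ and $c'<\beta<R/2$. For $e\in\{0,1\}$ we have
$$i\cdot2\alpha+(2j+e)\beta\le(2i+e)\alpha+j\cdot2\beta.$$
This matches the terms of the two sequences bijectively, and shows that $\mathcal N(2\alpha,\beta)\le\mathcal N(\alpha,2\beta)$. So there is an embedding $g:E(L,c')\to\mathring E(L',R)$.

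By Theorem \ref{mcduff}, the restriction of $g$ to $E(b,c')$ is isotopic to the inclusion. Extending the isotopy to the target and composing, we may assume that $g$ is the identity on $E(b,c')$. Its function $A$ then vanishes there. The suspension $\Sigma_\kappa g$ with $\kappa_j=1/d_j$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ellipsoid}]
Write $b=(b_1,\dots,b_n)$, and use exponents for repeated axes. The suspension in the theorem is $\Sigma_{1/R}$. By Lemma \ref{alex}, it suffices to show that any family
$$(D^j,\partial D^j)\to\big(\Emb(E,\CC^n),\Emb(E,\mathring E(b))\big)$$
can be deformed into the subspace, as a map of pairs, after enough suspensions. Here earlier suspensions have been absorbed into $E$ and $b$.

Choose $c'>c$ and $b'_i<b_i$ such that $2c'<\min(R,b'_1,\dots,b'_n)$ and the members over $\partial D^j$ map into $\mathring E(b')$. Choose $\Lambda>\max b_i$ so that all members map into $\mathring B^{2n}(\Lambda)$. Suspend $N$ times, and increase $\kappa$ from $1/R$ to $1/c'$. This is a homotopy of pairs. At its end all members map into $\mathring E(\Lambda^{\times n},c'^{\times N})$, and those over $\partial D^j$ map into $E'=\mathring E(b',c'^{\times N})$.

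Suppose that the $i$th axis of an ellipsoid containing $E'$ is $L>b_i$. Lemma \ref{four} lets us replace it by $\max(2L/3,b_i)$, at the cost of replacing one axis $c'$ by $R$, and keeps $E'$ fixed. If $N$ is large enough, repeating this gives an embedding
$$G:\mathring E(\Lambda^{\times n},c'^{\times N})\to\mathring E(b,R^{\times N})$$
which is the identity on $E'$. The maps $G_s(z)=G(sz)/s$, $0<s\le1$, are symplectic embeddings into $\CC^{n+N}$. They are the identity on $E'$, and are the identity everywhere when $s$ is small. Composing the family with the $G_s$ completes the deformation.
\end{proof}

\section{Products with large disks.}\label{disks}

Here we prove Theorem \ref{toric}, treating one coordinate at a time. Let $M$ be a symplectic manifold of dimension $2n-2$. For a positive function $r$ on $M$, put
$$Y(r)=\{(z,\xi)\in\CC\times M\mid\pi|z|^2<r(\xi)\}.$$

\begin{proposition}\label{one}
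Let $r$ be smooth and positive with complete Hamiltonian flow, and let $a>0$ be constant. Let $X\subset\CC^n$ be compact and star-shaped. Suppose that $f_0:X\to Y(r)$ and $f_1:X\to Y(a)$ are symplectic embeddings which are isotopic in $\CC\times M$. Then for every $S$ the embeddings $f_0\times\id$ and $f_1\times\id$ of $X\times B^2(S)$ are isotopic in $Y(r+a)\times\CC$.
\end{proposition}

\subsection{Spirals.}

We first move the embeddings off a ray. The next lemma is an isotopy version of a construction of Traynor \cite{T}.

\begin{lemma}\label{slit}
Given $\epsilon,L>0$, there is a Hamiltonian isotopy of $\CC$ which increases $\pi|z|^2$ by at most $\epsilon$ at all times and moves $B^2(L)$ off the ray $[0,\infty)$.
\end{lemma}

\begin{proof}
Off the ray, let $p=\pi|z|^2$ and $q=\frac1{2\pi}\arg z\in(0,1)$, so that $\omega_0=dp\wedge dq$. Let $H$ be the convolution of $\epsilon(\frac12-q)$ with a radially decreasing mollifier of scale $\eta$. Its gradient is bounded, so its flow is complete. Convolution commutes with rotations, and the angular derivative of $q$ is $1$ minus a positive measure on the ray. Hence $\dot p=-\partial_qH\le\epsilon$.

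Write $z=x+iy$. The function $\frac12-q$ is odd in $y$ and positive for $y>0$. So the real axis is invariant, and on it $\dot x=-\partial_yH=-(\epsilon/\eta)k(x/\eta)$. Here $k$ is a continuous positive function, independent of $\eta$, with a positive limit at $+\infty$. For small $\eta$, the time $-1$ flow therefore carries the ray out of $B^2(L)$.
\end{proof}

Let $\Pi$ be the plane with coordinates $(q,p)$ and form $dp\wedge dq$. By Lemma \ref{slit} we may assume that the first components of both $f_i$ lie in a closed topological disk disjoint from the ray. In polar coordinates they become embeddings
$$g_i=(q_i,p_i,\xi_i):X\to\Pi\times M.$$
For some $\delta>0$ these satisfy
\begin{equation}\label{bounds}
0<q_i<1,\qquad0<p_0<(1-\delta)\,r(\xi_0),\qquad0<p_1<(1-\delta)a.
\end{equation}
On our disk the polar coordinates extend to a symplectomorphism $\CC\to\Pi$, so $g_0$ and $g_1$ are isotopic in $\Pi\times M$. As $X$ is star-shaped, the isotopy extends to a compactly supported Hamiltonian isotopy. Let $\Phi$ be its time one map, with $\Phi\circ g_1=g_0$.

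Identify the added factor $\CC$ with $\Pi$. A Hamiltonian isotopy of this factor moves $B^2(S)$ to a disk $B$ in the strip $\RR\times(0,\delta a)$, whose points we denote by $(t,\tau)$. It suffices to join the $f_i\times\id$ as embeddings of $X\times B$. From now on we order the factors of the target as $\CC^*\times\Pi\times M$, with polar coordinates $(Q,P)\in\RR/\ZZ\times(0,\infty)$ on $\CC^*$.

Suppose $\gamma_t:X\to\Pi\times M$, $t\in\RR$, is a smooth family of symplectic embeddings, and $h_t\ge0$ are functions on $X$, such that
\begin{equation}\label{wander}
\gamma^*\omega=\omega_0-dh\wedge dt\ \text{ on }X\times\RR,\qquad\gamma_t(X)\cap\gamma_{t+j}(X)=\emptyset\ \text{ for }j\in\ZZ\setminus\{0\}.
\end{equation}
Its {\it spiral} is the map of $X\times\RR\times(0,\delta a)$ given by
$$\Gamma[\gamma](x,t,\tau)=\big(t\bmod1,\ \tau+h_t(x);\ \gamma_t(x)\big).$$
The first condition in (\ref{wander}) makes this symplectic, and the second makes it injective. Composing all the $\gamma_t$ with a fixed symplectomorphism preserves (\ref{wander}), with the same $h_t$.

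For example, let $\sigma_0,\sigma_1:\RR\to\RR$ be smooth and nondecreasing with $\sigma_i(t+1)=\sigma_i(t)+1$. Then
$$\gamma^i_t=(q_i-\sigma_i(t),\,p_i,\,\xi_i),\qquad h^i_t=\sigma_i'(t)\,p_i$$
satisfy (\ref{wander}). By (\ref{bounds}) both spirals lie in $\mathcal U=\{P<w(Q,r(\xi))\}$, where
$$w(Q,s)=(1-\delta)\big(\sigma_0'(Q)s+\sigma_1'(Q)a\big)+\delta(s+a).$$

\begin{lemma}\label{round}
There is a symplectomorphism $\Theta$ of $\CC^*\times\Pi\times M$ taking $\mathcal U$ to $\{P<r+a\}$. It depends smoothly on $\sigma_0,\sigma_1$, and is the identity when $\sigma_0(t)=\sigma_1(t)=t$.
\end{lemma}

\begin{proof}
The function $w$ is positive and $\int_0^1w\,dQ=s+a$. So $\theta(Q,s)=\frac1{s+a}\int_0^Qw$ defines a circle diffeomorphism for each $s>0$. Let $\phi_r^u$ be the flow of $r$. Let $\Theta$ act trivially on $\Pi$, and put
$$\Theta(Q,P,\xi)=\big(\theta,\ P/\theta_Q,\ \phi_r^u(\xi)\big),\qquad u=P\theta_s/\theta_Q,$$
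with $\theta$ and its partial derivatives evaluated at $(Q,r(\xi))$. This is a diffeomorphism preserving $r$. It pulls $dP\wedge dQ$ back to $dP\wedge dQ+du\wedge dr$, and $\omega_M$ back to $\omega_M-du\wedge dr$. As $\theta_Q=w/(r+a)$, the remaining assertions follow.
\end{proof}

\begin{lemma}\label{start}
For any $\sigma_0,\sigma_1$, the embeddings $f_i\times\id$ and $\Theta\circ\Gamma[\gamma^i]$ of $X\times B$ are isotopic in $\{P<r+a\}$.
\end{lemma}

\begin{proof}
The possible $\sigma_i$ form a convex set, so by Lemma \ref{round} we may assume that $\sigma_0(t)=\sigma_1(t)=t$ and $\Theta=\id$. For $0\le s\le1$, the linear map
$$(q,p;t,\tau)\mapsto\big((1-s^2)q+st,\ p+s\tau;\ \ t-sq,\ (1-s^2)\tau-sp\big)$$
preserves $p\,dq+\tau\,dt$. Its first component minus $s$ times its third is $q$. Hence it remains injective on $\{0<q<1\}$ when the first component is reduced modulo $1$.

Composing with $g_i\times\id$ gives an isotopy starting at $f_i\times\id$, which lies in $\{0<P<r+a\}$ by (\ref{bounds}). It ends at $(t,\,p_i+\tau;\ t-q_i,\,-p_i;\ \xi_i)$. A half turn of $\Pi$ takes this to $\Gamma[\gamma^i]$.
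\end{proof}

\subsection{The proof of Theorem \ref{toric}.}

We now splice the two spirals together, choosing $\gamma^0$ and $\gamma^1$ to move during different halves of each period.

\begin{proof}[Proof of Proposition \ref{one}]
Take $\sigma_0=0$ near $[0,\frac12]$ and $\sigma_1=0$ near $[-\frac12,0]$. Then $\gamma^0_t(X)\subset\{q>1\}$ for $t\le-\frac12$, and $\gamma^1_t(X)\subset\{q<0\}$ for $t\ge\frac12$.

Choose $C$ such that $p_0<C$ and $\Phi$ is supported in $\{|p|<C\}$. Let $\chi:\RR\to[0,1]$ be smooth, equal to $0$ near $q_0(X)\cup q_1(X)$ and to $1$ outside $(0,1)$. Define the shears
$$\Phi_\pm(q,p,\xi)=(q,\,p\pm2C\chi(q),\,\xi),$$
and set
$$\gamma_t=\Phi_-\circ\gamma^0_t\ \text{ for }t\le0,\qquad\gamma_t=\Phi\circ\Phi_+\circ\gamma^1_t\ \text{ for }t\ge0.$$
Take $h_t=h^0_t$ and $h_t=h^1_t$ respectively. Near $t=0$ both formulas give $\gamma_t=g_0$ and $h_t=0$, so the family is smooth.

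We check the disjointness in (\ref{wander}). For two times of the same sign it is inherited from $\gamma^0$ or $\gamma^1$. If $t\le0\le t'$ and $t'-t\ge1$, then at least one of the following holds.
\begin{enumerate}[I.]
\item $t\le-\frac12$. Then $\gamma_t(X)\subset\{p<-C\}$, while $\gamma_{t'}(X)\subset\{p>-C\}$.
\item $t'\ge\frac12$. Then $\gamma_{t'}(X)\subset\{p>2C\}$, while $\gamma_t(X)\subset\{p<C\}$.
\end{enumerate}
Thus $\Gamma[\gamma]$ is an embedding. Its image lies in $\mathcal U$. For $t\le0$ this is because $\Phi_-$ does not change $\xi$. For $t\ge0$ it is because the bound on $h^1_t$ given by (\ref{bounds}) does not involve $\xi$.

For the same reasons, deforming $\Phi_-$ and $\Phi\circ\Phi_+$ to the identity gives isotopies in $\mathcal U$ from $\Gamma[\Phi_-\circ\gamma^0]$ to $\Gamma[\gamma^0]$, and from $\Gamma[\Phi\circ\Phi_+\circ\gamma^1]$ to $\Gamma[\gamma^1]$.

Now restrict to $X\times B$, and slide $B$ along the strip. When $B$ lies in $\{t<0\}$, the spiral $\Gamma[\gamma]$ agrees on it with $\Gamma[\Phi_-\circ\gamma^0]$. When $B$ lies in $\{t>0\}$, it agrees with $\Gamma[\Phi\circ\Phi_+\circ\gamma^1]$. Hence $\Gamma[\gamma^0]$ and $\Gamma[\gamma^1]$ are isotopic in $\mathcal U$ as embeddings of $X\times B$. Compose with $\Theta$ and apply Lemma \ref{start}.
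\end{proof}

\begin{proof}[Proof of Theorem \ref{toric}]
Let $\Omega_j$ and $\Omega'_j$ be the projections of $\Omega$ and $\Omega'$ to the first $j$ coordinates. Then $x\in[0,\infty)^j$ lies in $\Omega'_j$ exactly when $(x-a)_+\in\Omega_j$, where $(x-a)_+$ has entries $\max(x_i-a_i,0)$.

We show by induction on $j$ that the embeddings $f_i\times\id$ of $X\times B^2(S)^j$ are isotopic in $Y_{\Omega'_j}\times\CC^n$. For $j=0$ this is the usual rescaling argument for embeddings of a star-shaped set in $\CC^n$.

Assume it for some $j<m$. Single out the coordinate $z=z_{j+1}$, so that the target is $\CC\times M$ with $M=Y_{\Omega'_j}\times\CC^{n-1}$. The function
$$\bar r(x)=\sup\{s\mid((x-a)_+,s)\in\Omega_{j+1}\}\in(0,\infty]$$
is lower semicontinuous on $\Omega'_j$. We view it as a function on $M$, with $x_i=\pi|z_i|^2$. On the compact image of $f_0\times\id$ we have $\pi|z|^2<\bar r$. Using a partition of unity, choose a smooth function $r$ of $x$ with $0<r<\bar r$ and $\pi|z|^2<r$ on this image.

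The flow of $r$ rotates the coordinates $z_1,\dots,z_j$, and so is complete. Apply Proposition \ref{one} to the star-shaped set $X\times B^2(S)^j$, with the constant $a_{j+1}$. Since $Y(r+a_{j+1})\times\CC\subset Y_{\Omega'_{j+1}}\times\CC^n$, this completes the induction.
\end{proof}

\end{document}
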